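# Separation of heat kernels: shortening, constant dimension and parallel transport under lower Ricci bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Starting from Savaré's self-improved Bakry–Émery estimates, we prove a dimension-free Harnack inequality for the divergence between two heat kernels with moving poles. We deduce three results. The Monge–Mather shortening principle holds at interior times in every RCD(K,N) space, with Lipschitz constants that depend on the space only through K and N. Every RCD(K,∞) space has constant dimension. Parallel transport along flows exists and is unique without any non-collapsing assumption. We also construct an RCD(K,∞) space with branching geodesics.

## 1. Results

Savaré [S] showed that the Bakry–Émery condition self-improves on RCD(K,∞) spaces, and Gigli [G2] built a second-order calculus on that result. We study how far this calculus controls the geometry: the distance between geodesics, the dimension, and the comparison of tangent spaces at different points. All reference measures have full support, and geodesics are minimizing with constant speed.

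### The shortening principle

**Theorem A.** *Let $(X,d,m)$ be RCD(K,N) with $N<\infty$. Let $\gamma,\eta:[0,1]\to X$ be geodesics of length at most $R$, and let $\delta\ge0$ satisfy*
$$d^2(\gamma_0,\gamma_1)+d^2(\eta_0,\eta_1)\le d^2(\gamma_0,\eta_1)+d^2(\eta_0,\gamma_1)+\delta^2. \tag{1.1}$$
*There are $C,\beta>0$, depending only on $N$ and $R^2\max(-K,0)$, such that for all $s,t\in(0,1)$*
$$d(\gamma_t,\eta_t)\le C\Lambda^\beta\big(d(\gamma_s,\eta_s)+\delta\big),\qquad \Lambda=\max\Big\{\frac{t(1-s)}{s(1-t)},\frac{s(1-t)}{t(1-s)}\Big\}. \tag{1.2}$$
*If $\omega:=d(\gamma_s,\eta_s)+\delta\le R$, then also $\max_{t\in[0,1]}d(\gamma_t,\eta_t)\le C_sR\,(\omega/R)^{1/(1+\beta)}$.*

One can take $\delta=0$ if $\gamma_0=\eta_0$. For example, if $K=0$, any two geodesics from the same point satisfy
$$C(N)^{-1}d(\gamma_{1/3},\eta_{1/3})\le d(\gamma_{2/3},\eta_{2/3})\le C(N)\,d(\gamma_{1/3},\eta_{1/3}).$$
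One can also take $\delta=0$ for any two geodesics in the support of an optimal dynamical plan. So along every $W_2$-geodesic $(\mu_t)$ with bounded supports, the optimal map $\operatorname{supp}\mu_s\to\operatorname{supp}\mu_t$ is bi-Lipschitz for $0<s,t<1$. No absolute continuity is needed.

*Previous results.* In Mather's classical lemma ([Ma], [V, Ch. 8]) the constants depend on more than the Ricci curvature. Under a Ricci bound alone, Colding–Naber [CN] controlled the distance for most pairs of nearby geodesics. Kapovitch–Li [KL] and Bruè–Semola [BS] obtained Lipschitz bounds on subsets of large measure. Rajala–Sturm [RS] proved essential non-branching, and Deng [De] proved that RCD(K,N) spaces are non-branching.

Deng's theorem is the case $\omega=0$ of Theorem A. To my knowledge, a linear estimate for every pair, with such constants, is new even on smooth manifolds. At the endpoints, Hölder cannot be improved to Lipschitz (Section 8).

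### Constant dimension

**Theorem B.** *The tangent module of an RCD(K,∞) space has constant dimension: there is $n\in\mathbb N\cup\{\infty\}$ such that its local dimension equals $n$ almost everywhere.*

*Previous results.* This was proved for Ricci limit spaces in [CN] and for RCD(K,N) spaces with $N<\infty$ in [BS]. Those proofs use volume doubling, which is unavailable for $N=\infty$. Brena–Gennaioli [BG] recently treated RCD(K,∞) spaces that are assumed to be $n$-rectifiable with $m=\mathcal H^n$. For CD(0,∞) spaces, Magnabosco [Mg] showed that the topological dimension need not be constant.

### Parallel transport

Call a vector field $(b_t)_{t\in[0,1]}$ *admissible* in either of two cases:

- **(a)** $X$ is RCD(K,N) with $N<\infty$, $b\in L^1([0,1];W^{1,2}_C(TX))$, $b_t\in D(\operatorname{div})$ for a.e. $t$, and $|b|$ and $\operatorname{div}b$ are bounded.
- **(b)** $X$ is RCD(K,∞) and $b_t=\nabla u$, with $u$ in the class $\mathcal T$ of test functions defined in Section 2.

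Let $F_t$ be the regular Lagrangian flow of $b$ [AT]. Write $\nabla^{\rm sym}b$ for the symmetric part of $\nabla b$, and define $J_t$ by $\langle J_tV,W\rangle=\langle V,\nabla_Wb_t\rangle$.

**Theorem C.** *Let $b$ be admissible.*

*(i) For $f\in W^{1,2}$, the function $f\circ F_t$ is Lusin–Lipschitz. There is a linear bijection $F_t^*$ of $L^0(TX)$ with $F_t^*(g\nabla f)=(g\circ F_t)\nabla(f\circ F_t)$ for all $g\in L^0$. It satisfies*
$$e^{-\Theta_t}|V|\circ F_t\le|F_t^*V|\le e^{\Theta_t}|V|\circ F_t,\qquad \Theta_t=\int_0^t\|\nabla^{\rm sym}b_s\|_{\rm op}\circ F_s\,ds.$$

*Call a family $(V_t)\subset L^0(TX)$ absolutely continuous along the flow if $F_t^*V_t=V_0+\int_0^t\dot v_s\,ds$ for all $t$, where $\dot v$ is jointly measurable and $\int_0^1|\dot v_s|\,ds<\infty$ a.e. For such a family set $\nabla_tV=(F_t^*)^{-1}\dot v_t-J_tV_t$.*

*(ii) For $h\in\mathcal T$, the constant family $\nabla h$ is absolutely continuous along the flow, and $\nabla_t\nabla h=\operatorname{Hess}h(b_t,\cdot)$. Any two absolutely continuous families satisfy*
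$$\langle V_t,W_t\rangle\circ F_t=\langle V_0,W_0\rangle+\int_0^t\big(\langle\nabla_sV,W_s\rangle+\langle V_s,\nabla_sW\rangle\big)\circ F_s\,ds. \tag{1.3}$$

*(iii) Every $V_0\in L^0(TX)$ extends uniquely to an absolutely continuous family with $\nabla_tV=0$. This parallel transport is a fibrewise linear isometric isomorphism.*

Case (a) includes interior segments of $W_2$-geodesics whose endpoints have bounded densities and bounded supports ([GM]; see the introduction of [CGP]). As in [CGP], parallel transport is defined along almost every trajectory.

*Previous results.* Gigli–Pasqualetto [GP] proposed a notion of parallel transport on RCD spaces and proved uniqueness, but not existence. Caputo–Gigli–Pasqualetto [CGP] proved both along flows on *non-collapsed* spaces, using [BDS]. We follow their scheme for defining $\nabla_t$, pulling back covectors instead of vectors. Theorem C removes the non-collapsing assumption and, in case (b), the dimension bound.

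Finally, Theorem A does need $N<\infty$.

**Theorem D.** *For some $K$ there is a compact RCD(K,∞) space with branching geodesics.*

### Method

We never differentiate the distance between two curves. We differentiate a statistical divergence between the heat kernels centred on them. Transport by a common vector field leaves this divergence unchanged, and the remaining error is absorbed by letting the heat flow run longer.

Several ideas come from earlier work: the overlap argument of [RS], the averaged excess estimate of [CN], Kuwada's duality [K], the maximal-function approach to flows of [CDL], and the Li–Yau integration of a differential inequality along a space-time path.

## 2. Preliminaries

Throughout, $X$ is RCD(K,∞), $\kappa=\max(-K,0)$ and $I(r)=\int_0^re^{-2\kappa s}ds$. Integrals over $X$ are against $m$. The heat kernel $p_r^x$ is a probability density, and $P_rf(x)=\int fp_r^x$ at every $x$. We use the following facts from [AGS, AGS2, S].

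For $f\in W^{1,2}$,
$$|\nabla P_rf|\le e^{\kappa r}P_r|\nabla f|. \tag{2.1}$$
For $f\in\mathrm{Lip}_b$ this holds at every point, with the slope of $P_rf$ on the left. For bounded Borel $f$, the function $P_rf$ is Lipschitz and
$$2I(r)|\nabla P_rf|^2\le P_r(f^2)-(P_rf)^2. \tag{2.2}$$
A Sobolev function with $|\nabla f|\le1$ has a 1-Lipschitz representative.

**Test functions.** Let
$$\mathcal T=\{f\in D(\Delta): f,\ \Delta f\in W^{1,2}\cap\mathrm{Lip}_b\}.$$
This class is stable under $P_r$ and dense in $W^{1,2}$, since it contains the time-mollified heat flows of functions in $L^2\cap L^\infty$.

For $f\in\mathcal T$, the function $w=|\nabla f|^2$ lies in $W^{1,2}$ and its Laplacian is a finite measure [S, Lemmas 2.6 and 3.2]. In particular,
$$\sup_{\varepsilon>0}\|\Delta P_\varepsilon w\|_1<\infty. \tag{2.3}$$
By [G2], $\nabla f\in W^{1,2}_C$. For bounded $b\in W^{1,2}_C$, the function $\langle b,\nabla f\rangle$ lies in $W^{1,2}$, with
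$$\nabla\langle b,\nabla f\rangle=\operatorname{Hess}f(b,\cdot)+J\nabla f. \tag{2.4}$$

For each $n$ choose a countable $W^{1,2}$-dense subset of $\{f\in\mathcal T:|f|,|\nabla f|\le n\}$, and let $\mathcal F$ be their union. By cutoff and mollification, every $f\in\mathrm{Lip}_b$ is, together with its gradient, a bounded a.e. limit of elements of $\mathcal F$.

**Maximal theorems** [St]. We have $\|\sup_rP_r|h|\|_2\le C\|h\|_2$. The operator $\mathcal Mh=\sup_r\frac1r\int_0^rP_s|h|\,ds$ is of weak type (1,1). Hence
$$\int_B\sqrt{\mathcal Mh}\le C\sqrt{m(B)\|h\|_1}. \tag{2.5}$$

**Lusin–Lipschitz functions.** A function is Lusin–Lipschitz if it is Lipschitz on each of countably many Borel sets covering almost all of $X$. Its gradient is defined by extension and locality. Restricting to sublevel sets of $g$ shows that
$$|f(x)-f(y)|\le d(x,y)(g(x)+g(y))\ \text{ on }E\quad\Longrightarrow\quad|\nabla f|\le2g\ \text{ a.e. on }E. \tag{2.6}$$

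## 3. A Harnack inequality for two heat kernels

For probability densities $p,q$, put $\sigma=(p+q)/2$ and $\theta=(p-q)/(p+q)$, with $0/0=0$. Le Cam's divergence is $D(p,q)=\int\theta^2\sigma\in[0,1]$. For bounded $g$,
$$\int\Big(g-\frac{g^2}2\Big)p-\int\Big(g+\frac{g^2}2\Big)q=D(p,q)-\int(g-\theta)^2\sigma. \tag{3.1}$$
Since $\int\min(p,q)=1-\int|\theta|\sigma\ge1-\sqrt D$, we have
$$D(p,q)\le\tfrac12\quad\Longrightarrow\quad\int\min(p,q)\ge\tfrac14. \tag{3.2}$$
Set $D_r(x,y)=D(p_r^x,p_r^y)$.

Let $Z$ be a standard normal variable. The divergence between the normal laws $\mathcal N(\lambda,1)$ and $\mathcal N(0,1)$ is
$$\Psi(\lambda)=1-e^{-\lambda^2/8}\,\mathbb E\frac1{\cosh(\lambda Z/2)}.$$
Thus $\Psi<1$ and $\Psi'>0$ on $(0,\infty)$. Also $\Psi(\lambda)\le\lambda^2/4$, by $\cosh z\le e^{z^2/2}$ and Jensen's inequality.

**Lemma 3.1.** $D_r(x,y)\le\Psi\big(d(x,y)/\sqrt{2I(r)}\big)\le d^2(x,y)/(8I(r))$.

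*Proof.* We first repeat an argument of Bakry–Ledoux [BL]. Let $\Phi$ be the normal distribution function and $\mathcal I=\Phi'\circ\Phi^{-1}$, so that $\mathcal I\mathcal I''=-1$. Suppose $\varepsilon\le f\le1-\varepsilon$ and $f-\varepsilon\in\mathcal T$, and put $f_s=P_{r-s}f$. The chain rule, Cauchy–Schwarz and (2.1) give
$$-\partial_s\big(P_s\mathcal I(f_s)\big)^2=2P_s\mathcal I(f_s)\;P_s\frac{|\nabla f_s|^2}{\mathcal I(f_s)}\ge2(P_s|\nabla f_s|)^2\ge2e^{-2\kappa s}|\nabla P_rf|^2.$$
Integrating in $s$ shows that $\Phi^{-1}(P_rf)$ is $(2I(r))^{-1/2}$-Lipschitz. Let $\lambda=d(x,y)/\sqrt{2I(r)}$. By approximation,
$$P_rf(x)\le\Phi\big(\Phi^{-1}(P_rf(y))+\lambda\big)\quad\text{for all Borel }f:X\to[0,1].$$
Hence, with $p=p_r^x$, $q=p_r^y$ and $\alpha,\alpha'\ge0$,
$$\int(\alpha p-\alpha' q)_+\le\sup_z\big(\alpha\Phi(z+\lambda)-\alpha'\Phi(z)\big).$$
Testing with half-lines shows that the right side is at most the corresponding integral for the pair $\mathcal N(\lambda,1),\mathcal N(0,1)$. Finally, for any pair of densities, the identity $\int_{-1}^1(\theta-c)_+dc=(1+\theta)^2/2$ gives
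$$1+D(p,q)=\int_{-1}^1\int\big((1-c)p-(1+c)q\big)_+\,dc.\qquad\square$$

Let $(b_t)$ be a bounded measurable family of vector fields and $(x_t)$ a Lipschitz curve. Define the *slip* $a_x(t,r)\in[0,\infty]$ as the least constant such that
$$\big|\partial_t[P_rf(x_t)]-P_r\langle b_t,\nabla f\rangle(x_t)\big|\le a_x(t,r)\sqrt{r\,P_r|\nabla f|^2(x_t)}\qquad\text{for all }f\in\mathcal F. \tag{3.3}$$
It is measurable, and for each $r$ it is defined for a.e. $t$.

Since $\|\sqrt p-\sqrt q\|_2^2\le2D(p,q)$, Lemma 3.1 shows that $t\mapsto\sqrt{p_r^{x_t}}$ is Lipschitz into $L^2$, hence a.e. differentiable. So $p=p_r^{x_t}$ is Lipschitz and a.e. differentiable in $L^1$, and its derivative $\dot p$ vanishes where $p$ does. At such times, dominated convergence extends (3.3) to all $f\in\mathrm{Lip}_b$.

**Proposition 3.2.** *Let $(x_\tau),(y_\tau)$ be Lipschitz curves on an interval $\mathsf I$ with endpoints $s,t$, in either order. Let $a=a_x+a_y$ be the sum of their slips relative to the same field $b$. If $L>0$ and $e^{2L}r\le1$, then*
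$$D_{e^{2L}r}(x_t,y_t)\le D_r(x_s,y_s)+\frac ML,$$
*where $M$ is either of the quantities*
$$\Big(\int_{\mathsf I}\operatorname*{ess\,sup}_{r\le\rho\le1}a(\tau,\rho)\,d\tau\Big)^2,\qquad 4|\mathsf I|\operatorname*{ess\,sup}_{r\le\rho\le1}\int_{\mathsf I}a(\tau,\rho)^2\,d\tau.$$

*Proof.* We may assume $M<\infty$ and, by reversing time, $s<t$.

*Step 1: dissipation.* Fix two poles. Let $p,q,\sigma,\theta$ refer to heat time $\rho$, and let $\theta_h$ refer to heat time $\rho+h$. The function $g_h=P_h\theta_h$ is Lipschitz and $|g_h|\le1$. By the semigroup property,
$$D_{\rho+h}=\int g_h(p-q)-\int P_h(\theta_h^2)\,\sigma.$$
Using (2.2) and (3.1), we get
$$\int(g_h-\theta)^2\sigma+2I(h)\int|\nabla g_h|^2\sigma\le D_\rho-D_{\rho+h}.$$
So $D_\rho$ is nonincreasing in $\rho$. Wherever it is differentiable, as $h\downarrow0$,
$$g_h\to\theta\ \text{ in }L^2(\sigma m),\qquad\limsup_h\int|\nabla g_h|^2\sigma\le-\tfrac12\partial_\rho D_\rho. \tag{3.4}$$

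*Step 2: moving the poles.* The function $D=D_\rho(x_\tau,y_\tau)$ is Lipschitz in $\tau$, uniformly for $\rho\in[r,1]$. Fix $(\tau,\rho)$ at which $a<\infty$ and $\dot p,\dot q,\partial_\tau D,\partial_\rho D$ exist. The left side of (3.1) is at most $D$, with equality for $g=\theta$. Therefore
$$\partial_\tau D=\int\Big(\theta-\frac{\theta^2}2\Big)\dot p-\int\Big(\theta+\frac{\theta^2}2\Big)\dot q=\lim_{h\downarrow0}\Big[\int\Big(g_h-\frac{g_h^2}2\Big)\dot p-\int\Big(g_h+\frac{g_h^2}2\Big)\dot q\Big].$$
Apply (3.3) to the two integrals in brackets. The terms containing $b$ add up to
$$\int\langle b_\tau,\nabla g_h\rangle\big((1-g_h)p-(1+g_h)q\big)=2\int\langle b_\tau,\nabla g_h\rangle(\theta-g_h)\sigma,$$
which tends to $0$ by (3.4). Since $|1\pm g_h|\le2$ and $p,q\le2\sigma$, the errors add up to at most $a\,(8\rho\int|\nabla g_h|^2\sigma)^{1/2}$. Thus
$$|\partial_\tau D|\le2a\sqrt{-\rho\,\partial_\rho D}\qquad\text{for a.e. }(\tau,\rho). \tag{3.5}$$

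*Step 3: integration.* Put $U(\tau,z)=D_{e^z}(x_\tau,y_\tau)$. Let $\zeta\le2/L$ be a smooth probability density supported in $[\log r,\log r+L]$. Let $\ell:[s,t]\to[0,L]$ be an absolutely continuous bijection with $\ell'>0$ a.e. The function
$$Y(\tau)=\int U(\tau,z)\,\zeta(z-\ell(\tau))\,dz$$
is absolutely continuous.

Because $U$ is nonincreasing in $z$, we have $Y(s)\le D_r(x_s,y_s)$ and $Y(t)\ge D_{e^{2L}r}(x_t,y_t)$. For the same reason, the singular part of its $z$-derivative is nonpositive. By (3.5),
$$Y'\le\int\big(2a\sqrt{-\partial_zU}+\ell'\partial_zU\big)\zeta(z-\ell)\,dz\le\frac1{\ell'}\int a(\tau,e^z)^2\,\zeta(z-\ell)\,dz.$$
For the first value of $M$, take $\ell'$ proportional to $\varepsilon+\operatorname{ess\,sup}_\rho a$ and let $\varepsilon\downarrow0$. For the second, take $\ell'=L/|\mathsf I|$, use $\zeta\le2/L$, and note that $z$ ranges over an interval of length $2L$. $\square$

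## 4. Proof of Theorem A

Rescale so that $R=1$. Constants now depend only on $N$ and $\kappa$. Laplacian comparison [G1] gives $\Delta d^2(o,\cdot)\le3N+\kappa\,d^2(o,\cdot)$. Integrating it along the heat flow gives the standard moment bound
$$P_r\big(d^2(o,\cdot)\big)(x)\le d^2(o,x)+C_0r\qquad\text{for }d(o,x)\le1,\ r\le1. \tag{4.1}$$
This bound is the only use of $N<\infty$ in the proof.

*Step 1: a common potential.* Write $\gamma^1=\gamma$ and $\gamma^2=\eta$, with lengths $\ell_1,\ell_2$. Condition (1.1) says exactly that there are constants $c_1,c_2$ with
$$c_i+\tfrac12\ell_i^2\le c_j+\tfrac12d^2(\gamma_0^j,\gamma_1^i)+\tfrac14\delta^2\qquad(i,j\in\{1,2\}).$$
Define
$$\phi_t(z)=\min\Big\{c_1+\frac{d^2(\gamma_0^1,z)}{2t},\ c_2+\frac{d^2(\gamma_0^2,z)}{2t},\ \max(c_1,c_2)+1\Big\}.$$
For $t$ in a compact interval $[t_0,t_1]\subset(0,1)$, this function is bounded and Lipschitz in $(t,z)$. By locality of the gradient, its right time derivative satisfies
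$$\partial_t^+\phi_t+\tfrac12|\nabla\phi_t|^2\le0\quad\text{a.e.} \tag{4.2}$$
The inequality $d^2(u,v)\le d^2(u,z)/t+d^2(z,v)/(1-t)$ gives, for $i=1,2$,
$$c_i+\frac{\ell_i^2}2-\frac{\delta^2}4-\frac{d^2(z,\gamma_1^i)}{2(1-t)}\le\phi_t(z)\le c_i+\frac{d^2(\gamma_0^i,z)}{2t}. \tag{4.3}$$

*Step 2: the slip.* Let $a_i$ be the slip of $\gamma^i$ relative to $b_t=\nabla\phi_t$, and let $p=p_r^{\gamma_t^i}$. Whenever $\dot p$ exists, the pointwise form of (2.1) gives, for all $g\in\mathrm{Lip}_b$,
$$\int g\dot p\le\tfrac12e^{2\kappa r}\ell_i^2+\tfrac12\int|\nabla g|^2p.$$
Take $g=f+\phi_t$ and use (4.2). For a.e. $t$ and all $f\in\mathrm{Lip}_b$,
$$\int f\dot p-\int\langle b_t,\nabla f\rangle p-\tfrac12\int|\nabla f|^2p\le\tfrac12e^{2\kappa r}\ell_i^2-\frac d{dt}\big[P_r\phi_t(\gamma_t^i)\big].$$
The supremum of the left side over $f$ is $\frac r2a_i(t,r)^2$. By (4.1) and (4.3),
$$P_r\phi_{t_1}(\gamma^i_{t_1})-P_r\phi_{t_0}(\gamma^i_{t_0})\ge\frac{(t_1-t_0)\ell_i^2}2-\frac{\delta^2}4-\frac{C_0r}2\Big(\frac1{t_0}+\frac1{1-t_1}\Big).$$
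Integrate in $t$ and use $e^{2\kappa r}-1\le Cr$. This gives
$$\int_{t_0}^{t_1}a_i(t,r)^2\,dt\le C\Big(\frac1{t_0}+\frac1{1-t_1}\Big)\qquad\text{for }\delta^2\le r\le1. \tag{4.4}$$

*Step 3: conclusion.* Write $d_t=d(\gamma_t,\eta_t)$. Suppose first that $\Lambda\le2$, and let $t_0<t_1$ be $s,t$ in increasing order. Then $t_1-t_0\le\min(t_0,1-t_1)$. By (4.4), for $r\ge\delta^2$ the second value of $M$ in Proposition 3.2 is at most a constant $M_0$.

Take $L=4M_0$, any $\omega'>d_s+\delta$, and $r=e^{2\kappa}\omega'^2$. If $r':=e^{2L}r\le1$, Lemma 3.1 and Proposition 3.2 give
$$D_{r'}(\gamma_t,\eta_t)\le\tfrac18+\tfrac14.$$
Integrate $d_t\le d(\gamma_t,\cdot)+d(\eta_t,\cdot)$ against the minimum of the two kernels. By (3.2) and (4.1),
$$d_t\le8\sqrt{C_0r'}=C\omega'.$$
If instead $r'>1$, then $\omega'$ is bounded below and $d_t\le d_s+2\le C\omega'$. In both cases we obtain $d_t+\delta\le C_1(d_s+\delta)$, with $C_1\ge2$.

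For general $s,t$, iterate this $\lceil\log_2\Lambda\rceil$ times. This proves (1.2) with $\beta=\log_2C_1$.

Finally, for $0<\varepsilon\le\frac12$, every $t\in[0,1]$ is within $\varepsilon$ of $[\varepsilon,1-\varepsilon]$. Hence $d_t\le2\varepsilon+C_s\varepsilon^{-\beta}\omega$. Take $\varepsilon=\frac12\omega^{1/(1+\beta)}$, or let $\varepsilon\downarrow0$ if $\omega=0$. $\square$

## 5. Differentiability of flows

Let $b$ be admissible. By [AT] (see also [CGP, §2.2]) there are flow maps $F_{s,t}$, for $s,t\in[0,1]$, such that
$$F_{t,t'}\circ F_{s,t}=F_{s,t'}\ \text{ a.e.},\qquad F_{s,s}=\mathrm{id},\qquad(F_{s,t})_\#m\le e^{|t-s|\,\|\operatorname{div}b\|_\infty}m. \tag{5.1}$$
Put $F_t=F_{0,t}$. Almost every trajectory is $\|b\|_\infty$-Lipschitz, and for $f\in W^{1,2}$,
$$f\circ F_t=f+\int_0^t\langle b_s,\nabla f\rangle\circ F_s\,ds.$$

**Lemma 5.1.** *There is a Borel function $G\ge1$ on $[0,1]\times X$, integrable on bounded sets, such that for a.e. $t$, all $f\in\mathcal T$ and all $r\in(0,1]$,*
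$$\big|\langle b_t,\nabla P_rf\rangle-P_r\langle b_t,\nabla f\rangle\big|\le G_t\sqrt{rP_r|\nabla f|^2}\quad\text{a.e.}$$

*Proof.* Denote the commutator on the left by $\mathcal C_rf$.

*Case (b).* By (2.1), the symmetric bilinear form
$$Q(u,f)=e^{2\kappa r}P_r\langle\nabla u,\nabla f\rangle-\langle\nabla P_ru,\nabla P_rf\rangle$$
is nonnegative a.e. Cauchy–Schwarz gives $|Q(u,f)|^2\le e^{2\kappa r}Q(u,u)P_r|\nabla f|^2$.

Since $\Delta u$ is Lipschitz, $|\nabla(P_ru-u)|\le Cr$. Thus $Q(u,u)\le P_rw-w+Cr$, where $w=|\nabla u|^2$. Now write
$$\mathcal C_rf=\langle\nabla(u-P_ru),\nabla P_rf\rangle-Q(u,f)+(e^{2\kappa r}-1)P_r\langle\nabla u,\nabla f\rangle.$$
This proves the estimate with $G=C(1+\sqrt{w^*})$, where $w^*=\sup_{r\le1}|P_rw-w|/r$.

Choose $\varepsilon_n\downarrow0$ with $P_{\varepsilon_n}w\to w$ a.e. Then $w^*\le\liminf_n\mathcal M(\Delta P_{\varepsilon_n}w)$. Integrability of $G$ follows from (2.3), (2.5) and Fatou's lemma.

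*Case (a).* Fix $t$ and put $k=|\nabla b_t|+|\operatorname{div}b_t|$. We use the commutator identity of [AT]. For $\varphi,g\in\mathcal T$, integration by parts and (2.4) give
$$\int\Delta\varphi\langle b_t,\nabla g\rangle-\varphi\langle b_t,\nabla\Delta g\rangle=\int-2\nabla^{\rm sym}b_t(\nabla\varphi,\nabla g)+\operatorname{div}b_t\,\big(\langle\nabla\varphi,\nabla g\rangle+\varphi\Delta g\big).$$
Replace $\varphi$ by $P_s\varphi$ and $g$ by $g_s=P_{r-s}f$. The left side becomes $\partial_s\int P_s\varphi\,\langle b_t,\nabla g_s\rangle$. Integrating in $s$ and varying $\varphi\ge0$, we get for a.e. $x$
$$|\mathcal C_rf|(x)\le2\int_0^r\!\!\int k\,\big(|\nabla p_s^x||\nabla g_s|+p_s^x|\Delta g_s|\big)\,dm\,ds. \tag{5.2}$$

For bounded $s$, the Gaussian estimates of [JLZ], with $d=d(x,\cdot)$, are
$$p_s^x\ge\frac{e^{-d^2/3s}}{C\,m(B_{\sqrt s}(x))},\qquad p_s^x+\sqrt s\,|\nabla p_s^x|\le\frac{Ce^{-d^2/5s}}{m(B_{\sqrt s}(x))}.$$
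Together with local doubling they have two consequences.

First, $|\nabla p_s^x|\le Cs^{-1/2}\sqrt{p_s^xp_{5s}^x}$. In particular,
$$|\Delta P_sf|^2(x)=\Big|\int\langle\nabla p_s^x,\nabla f\rangle\Big|^2\le Cs^{-1}P_s|\nabla f|^2(x).$$

Second, $p_s^x\le Cp_{s'}^x$ for $2s\le s'\le3s$. Hence $P_s(k^2)\le C\mathcal M(k^2)$ for $s\le5$.

Cauchy–Schwarz in (5.2) and (2.1) now give
$$|\mathcal C_rf|\le C\sqrt{\mathcal M(k^2)\,P_r|\nabla f|^2}\int_0^r\big(s^{-1/2}+(r-s)^{-1/2}\big)\,ds.$$
Take $G_t=C\big(1+\sqrt{\mathcal M(|\nabla b_t|^2)}\big)$ and use (2.5). $\square$

By (5.1) and Fubini, there is a set $X_0$ of full measure such that, for $x\in X_0$, the trajectory of $x$ has slip at most $G_t(F_tx)$ for a.e. $(t,r)$, and
$$A_{s,t}(x):=\Big|\int_s^tG_\tau(F_\tau x)\,d\tau\Big|<\infty.$$
Proposition 3.2 gives, for all $x,y\in X_0$, all $s,t$ and $e^{2L}r\le1$,
$$D_{e^{2L}r}(F_tx,F_ty)\le D_r(F_sx,F_sy)+\frac{(A_{s,t}(x)+A_{s,t}(y))^2}L. \tag{5.3}$$

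To recover gradients from (5.3), we use a pointwise central limit theorem. Part (i) of the next lemma is in the spirit of [ABT].

**Lemma 5.2.** *Let $f\in W^{1,2}$ be a Borel function.*

*(i) The function $Sf(x)=\sup_{r\le1}r^{-1/2}\int|f-f(x)|\,p_r^x$ satisfies $\|Sf\|_2\le C\|\nabla f\|_2$.*

*(ii) Let $\epsilon_r^f(x)$ be the bounded-Lipschitz distance between $\mathcal N(0,|\nabla f|^2(x))$ and the law of $(f-f(x))/\sqrt{2r}$ under $p_r^xm$. Then $\epsilon_r^f\to0$ a.e. as $r\downarrow0$.*

*Proof.* (i) By density and Fatou's lemma we may assume $f\in\mathcal T$. For $\chi\in L^2$ with $|\chi|\le1$, (2.1) and (2.2) give
$$P_r(f\chi)-P_rf\,P_r\chi=2\int_0^rP_s\langle\nabla P_{r-s}f,\nabla P_{r-s}\chi\rangle\,ds\le C\sqrt r\,P_r|\nabla f|.$$
The outer expressions are continuous, so the inequality holds everywhere. Taking the supremum over $\chi$ at each point yields
$$Sf\le C\sup_rP_r|\nabla f|+\sup_r|\psi_r|,\qquad\psi_r=r^{-1/2}(P_rf-f).$$
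The first term is controlled by the maximal theorem. For the second, $\psi_{0+}=0$, so
$$\sup_r\psi_r^2\le\int_0^\infty\big(\psi_r^2+(r\partial_r\psi_r)^2\big)\frac{dr}r.$$
By the spectral theorem, the right side has integral $C\|\nabla f\|_2^2$.

(ii) First let $f\in\mathcal T$ and $w=|\nabla f|^2\in W^{1,2}$. Fix $x$ with $Sw(x)<\infty$, and fix $\xi\in\mathbb R$. Put
$$z(s)=P_s\big(e^{i\xi(f-f(x))/\sqrt{2r}}\big)(x).$$
The chain rule gives, for $0<s\le r$,
$$\Big|z'(s)+\frac{\xi^2w(x)}{2r}z(s)\Big|\le\frac{|\xi|\,\|\Delta f\|_\infty}{\sqrt{2r}}+\frac{\xi^2\sqrt s}{2r}\,Sw(x).$$
Since $z(0)=1$, we get $z(r)=e^{-\xi^2w(x)/2}+O(\sqrt r)$. Lévy's continuity theorem proves the claim for $f\in\mathcal T$.

For general $f$ and any $h\in\mathcal T$, it follows that $\limsup_{r\to0}\epsilon_r^f\le S(f-h)+|\nabla(f-h)|$ a.e. Conclude by (i) and density. $\square$

**Proposition 5.3.** *Let $s\ne t$, $T=F_{s,t}$ and $A=A_{s,t}\circ F_{s,0}$. For $f\in W^{1,2}$, the function $f\circ T$ is Lusin–Lipschitz, and for an absolute constant $C$,*
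$$|\nabla(f\circ T)|\le e^{C(A+A^2)}\,|\nabla f|\circ T\quad\text{a.e.}$$

*Proof.* The map $r\mapsto p_r^x$ is continuous in $L^1$, so $\epsilon_r^f(x)$ is continuous in $r$. By the theorems of Lusin and Egorov, almost all of $X$ is covered by countably many compact sets $E$ with the following properties:

- $A$ is positive on $E$, and $A$, $f\circ T$ and $|\nabla f|\circ T$ are continuous on $E$;
- $\epsilon_r^f\circ T\to0$ uniformly on $E$;
- $D_{e^{2L}r}(Tx,Ty)\le D_r(x,y)+(A(x)+A(y))^2/L$ for $x,y\in E$ and $e^{2L}r\le1$, by (5.3).

Let $x_n\ne y_n$ tend to $x$ in $E$, and suppose that
$$\frac{f(Tx_n)-f(Ty_n)}{d(x_n,y_n)}\to\lambda\in(0,\infty].$$
Write $v=|\nabla f|(Tx)$ and $A=A(x)$. Choose an absolute $c>0$ with $\Psi(e^\tau)\ge\Psi(1)+c\tau$ for $0\le\tau\le1$. Set
$$L=A+4A^2/c,\qquad\tau=\frac{4A^2}{cL}\le\min(1,4A/c),\qquad r_n=\tfrac12d^2(x_n,y_n),\qquad r_n'=e^{2L}r_n.$$
By Lemma 3.1,
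$$\limsup_nD_{r_n'}(Tx_n,Ty_n)\le\Psi(1)+4A^2/L\le\Psi(e^\tau)<1. \tag{5.4}$$

Consider the laws of $(f-f(Ty_n))/\sqrt{2r_n'}$ under the two kernels in (5.4). If $\lambda<\infty$, they converge weakly to $\mathcal N(e^{-L}\lambda,v^2)$ and $\mathcal N(0,v^2)$. Use bounded continuous functions of this variable as $g$ in (3.1). If also $v>0$, we obtain
$$\liminf_nD_{r_n'}(Tx_n,Ty_n)\ge\Psi(e^{-L}\lambda/v).$$
If $\lambda=\infty$ or $v=0$, the two laws separate and the lower limit is $1$, which contradicts (5.4). Therefore
$$\lambda\le e^{L+\tau}v\le e^{C(A+A^2)}v.$$

This bounds $\lim_{\rho\to0}\mathrm{Lip}(f\circ T|_{E\cap B_\rho(x)})$ at every $x\in E$. By compactness, $f\circ T$ is Lipschitz on $E$. The gradient bound follows by locality. $\square$

Define $T^*$ on finite sums by
$$T^*\Big(\sum_i\mathbf 1_{E_i}\nabla f_i\Big)=\sum_i\mathbf 1_{T^{-1}E_i}\nabla(f_i\circ T).$$
By Proposition 5.3 this is well defined. It extends continuously to $L^0(TX)$, with
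$$T^*(gV)=(g\circ T)\,T^*V,\qquad|T^*V|\le e^{C(A+A^2)}|V|\circ T. \tag{5.5}$$
By locality, if $f$ is any Lusin–Lipschitz function, then so is $f\circ T$, and $\nabla(f\circ T)=T^*\nabla f$. Hence
$$F_{s,t}^*F_{t,t'}^*=F_{s,t'}^*. \tag{5.6}$$
In particular, $F_{s,t}^*$ is a bijection with inverse $F_{t,s}^*$.

## 6. Proof of Theorem B

Fix $n\in\mathbb N\cup\{\infty\}$, and let $E$ be the set where the local dimension equals $n$ [G2, §1.4]. Let $u\in\mathcal T$, and let $F_t$ be the flow of $\nabla u$.

By (5.5) and (5.6), fields $V_1,\dots,V_k$ are independent on a set $B$ if and only if $F_t^*V_1,\dots,F_t^*V_k$ are independent on $F_t^{-1}B$. Hence $\mathbf 1_E\circ F_t=\mathbf 1_E$ a.e.

Write $(F_t)_\#m=\rho_tm$. Applying (5.1) to $F_t$ and its inverse shows that $(\rho_t-1)/t$ is bounded in $L^\infty$. For Lipschitz $\chi$ with bounded support,
$$(\chi\circ F_t-\chi)/t\to\langle\nabla u,\nabla\chi\rangle\quad\text{in }L^1\text{ as }t\downarrow0.$$
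It follows that $(\rho_t-1)/t\to-\Delta u$ weakly-* in $L^\infty$.

Invariance of $E$ gives $\int_E(\chi\circ F_t-\chi)=\int_E\chi(\rho_t-1)$. Divide by $t$ and pass to the limit:
$$\int_E\langle\nabla u,\nabla\chi\rangle=-\int_E\chi\,\Delta u.$$
By density this holds for all $\chi\in W^{1,2}$. In particular, $\int_E\chi\Delta u=\int_Eu\Delta\chi$ for all $u,\chi\in\mathcal T$.

Thus $s\mapsto\int_EP_s\chi\,P_{r-s}u$ is constant, which gives $P_r(\mathbf 1_Eu)=\mathbf 1_EP_ru$ for all $u\in L^2$. Letting $u\uparrow1$, we get $P_r\mathbf 1_E=\mathbf 1_E$ a.e. The function $P_r\mathbf 1_E$ is continuous, $X$ is connected, and $m$ has full support. Hence $E$ or its complement is null. $\square$

## 7. Proof of Theorem C

By Theorem B, we can identify $L^0(TX)$ isometrically with $L^0(m;\mathbb H)$ for a single separable Hilbert space $\mathbb H$ [G2, §1.4].

*Step 1: gradients of test functions.* Let $h\in\mathcal T$, $f_s=\langle b_s,\nabla h\rangle$ and $k_s=f_s\circ F_s$. Then $h\circ F_t=h+\int_0^tk_s\,ds$. We claim that
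$$F_t^*\nabla h=\nabla h+\int_0^tF_s^*\nabla f_s\,ds. \tag{7.1}$$

It suffices to prove this on a compact set $E\subset X_0$ on which $A_{0,1}\le M$ and whose diameter is small in terms of $M$. For distinct $x,y\in E$, take $r=e^{2\kappa}d^2(x,y)$ and $L=16M^2$ in (5.3). This gives $D_{e^{2L}r}(F_sx,F_sy)\le\frac12$ for all $s$. By (3.2),
$$|k_s(x)-k_s(y)|\le d(x,y)\big(g_s(x)+g_s(y)\big),\qquad g_s:=|k_s|+C_M(Sf_s)\circ F_s.$$
By (2.4), (5.1) and Lemma 5.2(i), $\int_0^1\|g_s\|_2\,ds<\infty$.

Define the jointly measurable functions
$$k_s^n(z)=n\wedge\operatorname*{ess\,inf}_{y\in E,\ g_s(y)\le n}\big(k_s(y)+2n\,d(z,y)\big).$$
Each is bounded by $n$, is $2n$-Lipschitz, and equals $k_s$ a.e. on $E\cap\{g_s\le n\}$. Therefore, outside a null set, $k_s-k_s^n$ satisfies the hypothesis of (2.6) on $E$ with $g_s^n=4g_s\mathbf 1_{\{g_s>n\}}$. By Fubini, its integral in $s$ satisfies that hypothesis with $\int_0^1g_s^n\,ds$. Hence, a.e. on $E$,
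$$\Big|\nabla\int_0^t(k_s-k_s^n)\,ds\Big|+\int_0^t|\nabla(k_s-k_s^n)|\,ds\le4\int_0^1g_s^n\,ds\longrightarrow0.$$

For $k_s^n$ the gradient commutes with the integral, which after a cutoff is a Bochner integral in $W^{1,2}$. This proves (7.1). The integrand is jointly measurable, as the a.e. limit of $\nabla k_s^n$.

By (2.4), formula (7.1) says that $\nabla_t\nabla h=\operatorname{Hess}h(b_t,\cdot)$.

*Step 2: the pulled-back metric is absolutely continuous.* By (5.5) and (5.6),
$$F_t^*V(x)=B_t(x)V(F_tx)$$
for invertible operators $B_t(x)$ on $\mathbb H$, with $\|B_t^{\pm1}\|\le\exp\big(C(A_{0,1}+A_{0,1}^2)\big)$.

The map $t\mapsto F_t^*V$ is continuous in $L^0$. For $V=g\nabla h$ with $g$ bounded and continuous, this follows from (7.1). For general $V$ it follows by density, (5.1) and (5.5). So $B$ has a jointly measurable version.

Put $H_t=(B_t^{-1})^{\mathsf T}B_t^{-1}$. Applying (5.5) to $F_{s,t}$ and using (5.6), we get for every $s,t$
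$$H_s\le e^{2C(A_{s,t}+A_{s,t}^2)}H_t\quad\text{a.e.}$$
The same holds with $s$ and $t$ exchanged. Consequently
$$\|H_t(x)-H_s(x)\|\le C(x)A_{s,t}(x).$$
Extending from rational times, we may assume that $t\mapsto H_t(x)$ is absolutely continuous in operator norm for a.e. $x$. Since $\mathbb H$ is separable, it has a bounded weak derivative $\dot H_t(x)$ for a.e. $t$.

*Step 3: the Leibniz rule.* Let $V,W$ be absolutely continuous along the flow, and put $v_t=F_t^*V_t$ and $w_t=F_t^*W_t$. Then
$$\langle V_t,W_t\rangle\circ F_t=\langle H_tv_t,w_t\rangle$$
is absolutely continuous in $t$. By the product rule, its derivative equals the integrand of (1.3) plus $Z_t(v_t,w_t)$, where
$$Z_t(v,w)=\langle\dot H_tv,w\rangle+2\,(\nabla^{\rm sym}b_t\circ F_t)(B_t^{-1}v,B_t^{-1}w).$$
For a.e. $(t,x)$ this is a bounded bilinear form on $\mathbb H$, and it does not depend on the families $V,W$.

Take $V=\nabla h$ and $W=\nabla h'$ with $h,h'\in\mathcal F$. Then $\langle\nabla h,\nabla h'\rangle\in W^{1,2}$, and (1.3) holds by (2.4), the flow equation and Step 1. So $Z_t$ vanishes on all pairs of vectors of the form $B_t(x)\nabla h(F_tx)$, $h\in\mathcal F$. Gradients generate the tangent module, so these vectors have dense span for a.e. $(t,x)$. Hence $Z=0$, which proves (ii).

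*Step 4: conclusion.* Apply (1.3) to a family with $F_t^*V_t$ constant, for which $\nabla_tV=-J_tV_t$. This gives
$$\partial_t\big(|V_t|^2\circ F_t\big)=-2\,\nabla^{\rm sym}b_t(V_t,V_t)\circ F_t.$$
Gronwall's lemma yields the bounds in (i). The rest of (i) was proved in Section 5.

The equation $\nabla_tV=0$ is the linear equation
$$\dot v_t=B_t(J_t\circ F_t)B_t^{-1}v_t$$
in $\mathbb H$. For a.e. $x$, the norm of its coefficient is integrable in $t$. Picard iteration gives a unique solution, measurable in $x$, and an invertible solution operator. By (1.3), the resulting transport preserves inner products. This proves (iii). $\square$

## 8. Examples

**The endpoint estimate in Theorem A cannot be Lipschitz.** For $\lambda>0$, the completion of the Grushin half-plane $du^2+u^{-2\lambda}dv^2$, $u>0$, carries an RCD(0,N) structure for some $N<\infty$ [PW]. Let $\gamma_t=(t,0)$ and $\eta_t=(t,\varepsilon)$. Since $u$ is 1-Lipschitz, these are geodesics and satisfy (1.1) with $\delta=0$. Their distance at $t=\frac12$ is at most $2^\lambda\varepsilon$. By scaling, their distance at $t=0$ is $c\,\varepsilon^{1/(1+\lambda)}$.

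**Proof of Theorem D.** On $X=[0,\pi]\times(\mathbb R/2\pi\mathbb Z)^2$, with coordinates $(u,y,z)$, set
$$g=du^2+e^{2\psi}(dy^2+dz^2),\qquad\psi=\sqrt{\sin^2y+\sin^4u}-2\sin^2u,$$
$$m=e^{-W}\mathrm{vol}_g,\qquad W=(\sin u)^{-3}.$$
The tensor $g$ is continuous and positive definite on $X$, and smooth for $0<u<\pi$. Let $d$ be its length distance. The measure $m$ has full support. The construction is symmetric under $u\mapsto\pi-u$.

*Curvature.* For $0<u<\pi/2$ we have $\psi_u\le-2\sin u\cos u$. As $u\downarrow0$, the first derivatives of $\psi$ are bounded and the second derivatives are $O(u^{-2})$. Hence, for small $u$,
$$\operatorname{Ric}\ge-Cu^{-2}g,\qquad\operatorname{Hess}W=W''du^2+W'\psi_u\,(g-du^2)\ge c\,u^{-3}g.$$
So $\operatorname{Ric}+\operatorname{Hess}W\ge Kg$ on the whole interior, for some $K\in\mathbb R$.

The smooth manifolds $X_\varepsilon=\{\varepsilon\le u\le\pi-\varepsilon\}$ have convex boundary, because $\operatorname{Hess}u=\psi_u(g-du^2)$. With their intrinsic distances and the restricted measures, they are therefore RCD(K,∞) [H].

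Affine rescaling of $u$ maps $X$ onto $X_\varepsilon$ with bi-Lipschitz constant tending to $1$. Thus $X_\varepsilon\to X$ in the measured Gromov–Hausdorff sense, and $X$ is RCD(K,∞) by stability [AGS].

*Branching.* Work near the origin. Put $k(y)=\sqrt{e^{2\sin y}-1}$ for $y\ge0$ and $k(y)=0$ for $y\le0$. Define $h=z+\int_0^yk$.

On $\{u=0\}$ the metric is $g_0=e^{2|\sin y|}(dy^2+dz^2)$, and $g_0\ge dh^2$. Along any curve in $\{u=0,\ y\ge0\}$ that solves $dy/dz=k(y)$, the function $h$ is an arclength parameter. Since $k(y)\sim\sqrt{2y}$, this equation has two solutions that vanish for $z\le0$: the zero solution, and one that is positive for $z>0$.

Both curves are minimizing near the origin. Indeed, $\psi\ge|\sin y|-2u^2$, so near the origin
$$g\ge du^2+e^{-4u^2}g_0\ge du^2+\cos^2(3u)\,dh^2.$$
Thus $(u,h)$ is a length-nonincreasing map from a neighbourhood of the origin to the round sphere of radius $1/3$. It maps each of the two curves, preserving length, onto an arc of the equator. For short arcs, no competitor inside the neighbourhood can be shorter, and competitors that leave it are longer. The two curves are therefore geodesics that agree on an initial segment and then separate. $\square$
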